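\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\fG}{\mathsf G}
\newcommand{\bl}{\mathbf l}

\title[A local version of Berestovskii's structure theorem]{A local version of Berestovskii's structure theorem in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a locally compact, locally connected and locally homogeneous metric space always carries a transitive, locally compact local group of isometries. No bound on the dimension is assumed. It follows that every locally homogeneous, locally compact length space is locally an inverse limit of locally homogeneous sub-Finsler manifolds, which solves a problem of Lebedeva and Nepechiy. The compact ones are covered by homogeneous spaces.
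\end{abstract}

\maketitle

\section{Introduction}

A metric space is \emph{locally homogeneous} if any of its points can be sent to any other by an isometry between open neighborhoods. We determine the local structure of such spaces, of finite or infinite dimension. The main result is the following.

\begin{thmint}\label{A}
Let $X$ be a locally compact, locally connected and locally homogeneous metric space. For every $p\in X$, there is a locally compact and effective local topological group of isometries acting transitively on $(X,p)$.
\end{thmint}

If $X$ is globally homogeneous, its isometry group is locally compact and the solution of Hilbert's fifth problem applies to it. In this way Berestovskii \cite{Be1,Be2} obtained the structure theory of homogeneous length spaces:
\begin{itemize}
\item[(B1)] \emph{A homogeneous, locally compact length space is an inverse limit of homogeneous manifolds with length metrics.}
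\item[(B2)] \emph{A homogeneous manifold with a length metric is a sub-Finsler coset space of a Lie group.}
\end{itemize}
The local theory does not reduce to the global one, because a locally homogeneous Riemannian manifold need not be locally isometric to a homogeneous one \cite{Ko}. Building on Goldbring's solution of the local fifth problem \cite{Go}, the following results were proved in \cite{Pe}, \cite{LN} and \cite{HN}, respectively:
\begin{itemize}
\item[(L1)] \emph{A locally homogeneous $C^1$-Riemannian manifold is real analytic, provided that it carries a transitive, effective, locally compact local group of isometries.}
\item[(L2)] \emph{A locally homogeneous $C^0$-Riemannian manifold is smooth.}
\item[(L3)] \emph{An $\mathrm{RCD}(K,N)$ space which is locally homogeneous as a metric measure space is a smooth Riemannian manifold.}
\end{itemize}
In \cite{LN}, Lebedeva and Nepechiy ask for a full description of locally homogeneous, locally compact length spaces, similar to Berestovskii's, ``without assuming any regularity on the metric and topology''.

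The obstacle is to find a group at all. Composing local isometries shrinks their domains, and in infinite dimension there may be no ball to which all isometry germs at a point extend (Remark \ref{tori}). Theorem \ref{A} overcomes this, and it leads to the requested description.

\begin{thmint}\label{B}
Let $X$ and $p$ be as in Theorem \ref{A}. There are an open neighborhood $U$ of $p$ and compact groups $N_1\supset N_2\supset\cdots$ of isometries of $U$ with the following properties.
\begin{itemize}
\item[i)] Each orbit space $X_j=N_j\backslash U$ is a local factor space of a Lie group, with an invariant distance $d_j$. Moreover $U=\varprojlim X_j$, and $d_j$ increases uniformly to the distance of $U$.
\item[ii)] If $X$ is a length space, then $d_j$ is locally an invariant sub-Finsler distance.
\item[iii)] For each $j$, some neighborhood of $p$ is homeomorphic to the product of a cube and the compact homogeneous space $N_jp$. If $X$ has finite topological dimension or is locally contractible, then $U=X_j$ for large $j$, so that $X$ is a manifold.
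\end{itemize}
\end{thmint}

Length spaces are locally connected, so (i) and (ii) are the local forms of (B1) and (B2), with no additional hypothesis. We also obtain a global statement, in the spirit of Singer's theorem on complete Riemannian manifolds \cite{Si}. A covering has to be chosen here, since a universal one may not exist.

\begin{thmint}\label{C}
Every compact, locally homogeneous length space is the quotient of a homogeneous, locally compact length space by a group of isometries acting freely and properly discontinuously. The same holds for any complete, locally compact length space whose balls of some fixed radius are all isometric as pointed spaces.
\end{thmint}

Our starting point is the method of Pediconi \cite{Pe}. He averages over a small compact subgroup to obtain an invariant map, concludes that the subgroup is trivial, applies Goldbring's theorem and identifies the space with a local factor space. In our setting small subgroups do exist. We use the average to show that, all together, they generate a compact group $N$. We then prove that local isometries normalize $N$, and that modulo $N$ the loss of domain can be undone. The first of these steps adapts the subgroup trapping argument of Gleason and Yamabe \cite{Gl,Ya} (see \cite[Ch.~5]{Ta}) to a situation with no ambient group. The second resembles the classical comparison of local and restricted holonomy \cite[Ch.~II, \S10]{KN}.

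Local groups were extracted from equicontinuous pseudogroups in \cite{AC}, under assumptions of compact generation and unique continuation. We need no assumption of the first kind, and we prove the second. The recently announced proof of the Hilbert--Smith conjecture \cite{OA}, which concerns groups acting on manifolds, is not used.

Sections \ref{spaces} and \ref{groups} contain preliminaries on metric spaces and on groups. Section \ref{unique} establishes unique continuation for local isometries. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections \ref{pfA}, \ref{pfB} and \ref{pfC}.

\section{Locally homogeneous metric spaces}\label{spaces}

\subsection{Notation}
Let $(X,d)$ and $p$ be as in Theorem \ref{A}. For a point or a subset $C$, put $B(C,r)=\{y: d(y,C)<r\}$. An \emph{isometry} is a distance preserving bijection. We write $\cI_r(x,y)$ for the set of isometries $B(x,r)\to B(y,r)$ sending $x$ to $y$, and $K_r(x)=\cI_r(x,x)$. If $f\in\cI_r(x,y)$ and $d(x,z)+t\le r$, then $f$ restricts to an element of $\cI_t(z,fz)$.

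We first arrange that balls are connected. Replace $X$ by the component of $p$, which is open, and let $d'(x,y)$ be the infimum of the diameters of the connected sets containing $x$ and $y$. This is a distance, it induces the topology of $X$ by local connectedness, and its open balls are connected. A $d$-isometry between open sets preserves $d'$ on a small neighborhood of each point. Up to the end of Section \ref{pfA}, \emph{we write $d$ for $d'$, and require all isometries to preserve both distances}. The space is still locally homogeneous in this sense. For a length space $d'=d$, so nothing has changed.

The Arzel\`a--Ascoli theorem, applied to the maps and to their inverses, gives the following fact.
\begin{itemize}
\item[(AA)] \emph{Let $C_i\to C$ and $C_i'\to C'$ be compact sets converging in the Hausdorff distance, and let $f_i:B(C_i,r)\to B(C_i',r)$ be isometries with $f_iC_i=C_i'$. If all these neighborhoods lie in one compact set, then a subsequence converges locally uniformly to an isometry $f:B(C,r)\to B(C',r)$ with $fC=C'$.}
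\end{itemize}
In particular, if $B(C,r)$ is relatively compact, its isometries preserving $C$ form a compact group, on which pointwise and uniform convergence agree.

\subsection{Uniform homogeneity and invariant measure}
We begin with a standard category argument (compare \cite{LN}).

\begin{lemma}\label{baire}
There is $R>0$ such that $B(p,3R)$ is relatively compact and $\cI_R(x,y)\neq\emptyset$ for all $x,y\in B(p,R)$.
\end{lemma}

\begin{proof}
Choose $a$ with $B(p,3a)$ relatively compact. The sets $\{x\in B(p,a):\cI_{a/k}(p,x)\neq\emptyset\}$, $k\geq1$, cover $B(p,a)$, and they are closed in it by (AA). By Baire's theorem, one of them contains a ball $B(q,b)$. Take $f\in\cI_{a/k}(p,q)$ and $R=\min(b,a/2k)$. For $x\in B(p,R)$, the map $f$ restricts to an element of $\cI_R(x,fx)$. Also $fx\in B(q,b)$, so $\cI_R(p,fx)\ne\emptyset$. Hence $\cI_R(p,x)\neq\emptyset$.
\end{proof}

After rescaling, we may assume from now on that
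\begin{equation}\label{norm}
\overline{B(p,300)}\text{ is compact},\qquad \cI_{100}(x,y)\neq\emptyset\ \text{ for all }x,y\in B(p,100).
\end{equation}
We also fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. The next lemma is a variant of Haar's construction (compare \cite{Lo}).

\begin{lemma}\label{measure}
There is a Radon measure $\mu$ on $B(p,100)$ which is positive on all balls centered at $p$ and invariant under all isometries between open subsets of $B(p,100)$.
\end{lemma}

\begin{proof}
For $C\subset B(p,100)$ compact, let $n_j(C)$ be the largest cardinality of a $1/j$-separated subset of $C$. Put $\lambda(C)=\lim_\omega n_j(C)/n_j(\overline{B(p,1)})$. By \eqref{norm}, $C$ is covered by finitely many isometric copies of $B(p,1)$, so $\lambda(C)<\infty$. The function $\lambda$ is monotone, subadditive, additive on disjoint compact sets and invariant under isometries. Hence $\mu(O)=\sup\{\lambda(C):C\subset O\}$, for $O$ open, defines an invariant Radon measure \cite[\S53]{Ha}. We have $\mu(B(p,2))\ge1$, and $B(p,2)$ is covered by finitely many copies of any given small ball centered at $p$. Such a ball therefore has positive measure.
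\end{proof}

\section{Groups of transformations}\label{groups}

\subsection{Compact groups}
By the Peter--Weyl theorem, a compact group has arbitrarily small closed normal subgroups with Lie quotient. Moreover, a closed subgroup is determined by its images under the finite-dimensional unitary representations of the group.

The \emph{type} of a compact Lie group is the pair formed by its dimension and its number of components. A proper closed subgroup has a strictly smaller type in the lexicographic order. Consequently:
\begin{itemize}
\item[(T)] \emph{Two nested compact Lie groups of the same type coincide. A nonempty family of closed subgroups of a compact Lie group which is totally ordered by inclusion is countable and has a least element.}
\end{itemize}
We also need a classical rigidity property.

\begin{lemma}\label{rigid}
Let $A$ be a compact group and let $\rho_i,\rho:A\to\mathrm U(n)$ be continuous homomorphisms with $\rho_i\to\rho$ pointwise. Then $\rho_i$ is conjugate to $\rho$ for large $i$.
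\end{lemma}

\begin{proof}
The characters converge in $L^2(A)$ by dominated convergence. By the orthogonality relations, characters of inequivalent representations are at distance at least $1$.
\end{proof}

The following result is used only for the last assertion of Theorem \ref{B}.

\begin{theorem}[\cite{HK}]\label{HK}
A locally contractible coset space of a compact group is a manifold.
\end{theorem}

\subsection{Local groups}
We use local topological groups and their local actions as in \cite[\S3.2]{Pe}, with a metric space in place of a manifold. A local group of isometries $G$ acting on $(X,p)$ is \emph{effective} if only its unit fixes a neighborhood of $p$ pointwise. We call it \emph{transitive} if $Vp$ is a neighborhood of $p$ for every neighborhood $V$ of the unit.

\begin{theorem}\label{GY}
Let $G$ be a metrizable, locally compact local group. Then $G$ is locally isomorphic to a locally compact group $\fG$ having compact normal subgroups $N_1\supset N_2\supset\cdots$ which shrink to the unit and for which $\fG/N_j$ is a Lie group. Every one-parameter subgroup of $\fG/N_j$ lifts to $\fG$.
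\end{theorem}

The passage from $G$ to a global group is \cite[Thm 1.1]{DG}, which rests on \cite{Go}. The Gleason--Yamabe theorem \cite{Ya,MZ} provides the $N_j$ after passing to an open subgroup. For the lifting property, see \cite[Ch.~4]{HM}.

Let $V$ be a symmetric open neighborhood of the unit in a Lie group, and let $H$ be a closed sub-local group of $V^6$. The \emph{local factor space} is the quotient of $V$ by the relation $g^{-1}g'\in H$. It has a real analytic structure for which the projection is a submersion and the local action by left translations is analytic (see \cite{Mo} and \cite[\S6]{Pe}).

\section{Unique continuation of local isometries}\label{unique}

\begin{prop}\label{UC}
Let $Z\subset B(p,100)$ be open and connected, and let $f,g$ be isometries of $Z$ onto open subsets of $X$. If $f=g$ on a nonempty open set, then $f=g$.
\end{prop}

\begin{proof}
Let $O$ be the interior of $\{f=g\}$ and suppose that $O\neq Z$. Choose $z\in Z\cap\partial O$. For small $t$, the map $h=g^{-1}f$ belongs to $K_{2t}(z)$. Let $O_1$ be a component of $O\cap B(z,t)$. It is open, and since $B(z,t)$ is connected, it has a boundary point $z'\in B(z,t)$. By local connectedness $z'\notin O$.

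The set $Z_0=O_1\cup\{z'\}$ is connected. Let $A\subset K_{2t}(z)$ be the compact group fixing $Z_0$ pointwise, so that $h\in A$. Choose $z_1\in O_1$ and $0<s\le t$ with $B(z_1,s)\subset O_1$. For $y\in Z_0$ and $e\in\cI_s(p,y)$, define
\[
\rho_e:A\to K_s(p),\qquad \rho_e(a)=e^{-1}ae .
\]
Fix a finite-dimensional unitary representation $\pi$ of $K_s(p)$. Changing $e$ conjugates $\rho_e$, so the kernel of $\pi\rho_e$ depends only on $y$. If $y_i\to y$ in $Z_0$ and $e_i\in\cI_s(p,y_i)$, then by (AA) a subsequence of the $\rho_{e_i}$ converges pointwise to $\rho_e$ for some $e\in\cI_s(p,y)$. By Lemma \ref{rigid} the kernel is locally constant in $y$, hence constant on $Z_0$.

Intersecting over all $\pi$, we find that the subgroup of $A$ acting trivially on $B(y,s)$ does not depend on $y\in Z_0$. It contains $h$ for $y=z_1$, hence also for $y=z'$. Thus $z'\in O$, a contradiction.
\end{proof}

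\section{Proof of Theorem \ref{A}}\label{pfA}

\subsection{Small groups generate a compact group}
Let $0<\delta\le1/2$. A \emph{$\delta$-group at $x$} is a compact group $K$ of isometries of a set $D_K=B(C,50)$ such that $C$ is the orbit $Kx$ and every element of $K$ moves every point of $D_K$ by at most $\delta$.

Let $Q=Q_\delta$ be the union of all $\delta$-groups at points of $B(p,10)$. It is closed under inversion, it contains identity maps, and all its elements are defined on $B(p,40)$. Denote by $Q^np$ the set of points $q_n\cdots q_1p$ with $q_i\in Q$. These sets increase with $n$, and we use them only while they remain in $B(p,4)$. In that case every word $w$ of length at most $n$ restricts to an element of $\cI_{30}(p,wp)$.

\begin{lemma}\label{slow}
For all $u\in(0,1)$ and $m\in\mathbb N$ there is $\delta_0>0$ with the following property. If $\delta<\delta_0$, $n\ge1$ and $Q^np\subset B(p,2)$, then $Q^{mn}p\subset B(Q^np,2u)$.
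\end{lemma}

\begin{proof}
Put $E_j=B(Q^jp,u)\subset B(p,3)$ for $0\le j\le n$, and define
\[
\psi=\frac1n\sum_{j=0}^{n-1}\mathbf 1_{E_j},\qquad
\varphi(x)=\int\psi(y)\,\big(u-d(x,y)\big)_+\,d\mu(y).
\]
Then $\varphi$ vanishes outside $B(Q^np,2u)\subset B(p,4)$. Since $\psi=1$ on $B(p,u)$, we have
\[
\varphi(p)=c:=\int\big(u-d(p,y)\big)_+\,d\mu(y)>0 .
\]

Let $K\subset Q$ be a $\delta$-group and $q\in K$. As $q^{\pm1}E_j\subset E_{j+1}$, we have $|\psi\circ q-\psi|\le1/n$ on $D_K$, and this difference vanishes outside $B(p,4)$. The invariance of $\mu$ gives, for $x\in D_K$,
\[
\varphi(qx)-\varphi(x)=\int_{D_K}\big(\psi(qy)-\psi(y)\big)\big(u-d(x,y)\big)_+\,d\mu(y).
\]
Hence $\varphi\circ q-\varphi$ is $v/n$-Lipschitz on $D_K$, where $v=\mu(B(p,4))$.

Now average with the normalized Haar measure of $K$:
\[
\bar\varphi=\int_K\varphi\circ k\,dk .
\]
The function $\bar\varphi$ is $K$-invariant, and $\varphi-\bar\varphi$ is $v/n$-Lipschitz. Therefore
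\[
|\varphi(qx)-\varphi(x)|=|(\varphi-\bar\varphi)(qx)-(\varphi-\bar\varphi)(x)|\le v\delta/n .
\]
Take $\delta_0=c/(mv)$. By induction on $k\le mn$, we get $\varphi\ge c-kv\delta/n>0$ on $Q^kp$. The claim follows.
\end{proof}

\begin{prop}\label{trap}
There is $\delta>0$ such that $Q_\delta^np\subset B(p,1)$ for all $n$.
\end{prop}

\begin{proof}
Suppose not. Take $\delta_i\to0$, write $Q_i=Q_{\delta_i}$, and let $n_i$ be the least integer with $Q_i^{n_i}p\not\subset B(p,1)$. Then $Q_i^{n_i}p\subset B(p,2)$. All limits below are taken along $\omega$, and conditions on $i$ are required for $\omega$-almost all $i$.

For a sequence $\bl=(l_i)$ with $1\le l_i\le n_i$, let $A_\bl$ be the compact set of all limits of points $x_i\in Q_i^{l_i}p$. By Lemma \ref{slow}, for every fixed $m$ the limits of points of $Q_i^{ml_i}p$ form the same set $A_\bl$. Let $A$ be the set obtained for $l_i=n_i$. It contains $p$ and a point at distance $1$ from $p$.

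Consider sequences of words $w_i$ in $Q_i$ of length at most $ml_i$, where $m$ is arbitrary but independent of $i$. Such a sequence has a distance preserving limit on $B(p,30)$. This limit maps $A$ into $A$, because $w_iQ_i^{n_i}p\subset Q_i^{(m+1)n_i}p$. The class of these sequences is closed under products and inverses. So the limits form a group of isometries of $A$. Let $H_\bl$ be its closure in the compact group of all isometries of $A$. Then $H_\bl\,p=A_\bl$. Since $\omega$ is an ultrafilter, the groups $H_\bl$ are totally ordered by inclusion. The largest one, $H$, is transitive on $A$.

Choose a closed normal subgroup $H'\subset H$ such that $H/H'$ is a Lie group and $H'p\neq A$. The function $f=d(\cdot,H'p)$ is $1$-Lipschitz on $X$ and $H'$-invariant on $A$. It satisfies $f(p)=0$ and $\tau_0:=\max_Af>0$. Given $\tau\in(0,\tau_0)$, let $l_i$ be the least $l$ for which $\sup f(Q_i^lp)\ge\tau$. Then $1\le l_i\le n_i$, and this supremum is at most $\tau+\delta_i$. Hence
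\[
\max f(H_\bl\,p)=\max f(A_\bl)=\tau .
\]
The left-hand side depends only on the image of $H_\bl$ in $H/H'$. We have thus found an uncountable chain of closed subgroups of $H/H'$, contradicting (T).
\end{proof}

Fix such a $\delta$. Let $\Sigma$ be the closure of $\bigcup_nQ^np$ and put $D=B(\Sigma,30)$. Then $B(p,30)\subset D\subset B(p,31)$. The set $D$ is connected, being a union of balls which contain $p$. Let $M$ be the compact group of isometries of $D$ preserving $\Sigma$. Every element of $Q$ restricts to an element of $M$.

\subsection{Normality}
For $x\in B(p,5)$ and $0<t\le5$, let $N(x,t)$ be the closed subgroup of $M$ generated by the $\delta$-groups at points of $B(x,t)$. Put $N=N(p,5)$.

\begin{lemma}\label{conj}
Let $x\in B(p,5)$ and $g\in\cI_{60}(p,x)$. There is a unique continuous homomorphism $\rho_g:N\to M$ such that
\begin{equation}\label{comm}
\rho_g(a)\circ g=g\circ a\quad\text{on }B(p,20),\qquad\text{for all }a\in N .
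\end{equation}
It maps $N(p,t)$ onto $N(x,t)$ for every $t\le5$. If $g_i\to g$, then $\rho_{g_i}\to\rho_g$ pointwise.
\end{lemma}

\begin{proof}
For $y\in B(p,5)$, conjugation by $g$ is a bijection from the $\delta$-groups at $y$ to the $\delta$-groups at $gy\in B(p,10)$. Let $\Gamma\subset M\times M$ be the closed subgroup generated by the pairs $(q,gqg^{-1})$, where $q$ runs over these groups and $y$ over $B(p,5)$.

Let $w$ be a word in the maps $q$, and let $w'$ be the same word in the maps $gqg^{-1}$. Each $q$ preserves $D$, so $w'(gz)=g(wz)$ for $z\in D$. If $z\in B(p,20)$, then $gz\in D$, and the left-hand side is the value at $gz$ of the element of $M$ defined by $w'$. Hence every $(a,a')\in\Gamma$ satisfies $a'g=ga$ on $B(p,20)$. By Proposition \ref{UC}, this equation determines $a'\in M$. So $\Gamma$ is the graph of a homomorphism $\rho_g$, which is continuous because $\Gamma$ is compact.

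The statement about $N(p,t)$ follows by looking at generators. Finally, any limit point of $\rho_{g_i}(a)$ in $M$ satisfies the equation \eqref{comm} which characterizes $\rho_g(a)$.
\end{proof}

\begin{prop}\label{normal}
We have $N(x,1)=N$ for every $x\in B(p,4)$. In particular, $\rho_g(N)=N$ whenever $g\in\cI_{60}(p,x)$ and $x\in B(p,4)$.
\end{prop}

\begin{proof}
Fix a finite-dimensional unitary representation $\pi$ of $M$. Let $x_i\to x$ in $B(p,5)$ and choose $g_i\in\cI_{60}(p,x_i)$. By (AA), a subsequence converges to some $g\in\cI_{60}(p,x)$. By Lemmas \ref{conj} and \ref{rigid}, along this subsequence $\pi\rho_{g_i}$ is eventually conjugate to $\pi\rho_g$. Then $\pi N(x_i,t)$ is conjugate to $\pi N(x,t)$. So, for each $t$, the type of $\pi N(x,t)$ is locally constant in $x$. It is therefore constant on the connected set $B(p,5)$.

By (T), there is $t_0\le1$ such that $\pi N(p,t)=\pi N(p,t_0)$ for all $t\le t_0$. Comparing types and using (T) again, we get
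\[
\pi N(x,t)=\pi N(x,t_0)=:\Lambda(x)\qquad\text{for all }x\in B(p,5),\ t\le t_0 .
\]
If $d(x,x')<t_0/2$, then $N(x',t_0/2)\subset N(x,t_0)$, so $\Lambda(x')\subset\Lambda(x)$. By symmetry $\Lambda(x')=\Lambda(x)$. Hence $\Lambda$ is constant on $B(p,5)$. It contains the image of every $\delta$-group at every point of this ball, so $\Lambda=\pi N$. For $x\in B(p,4)$ it follows that
\[
\pi N=\Lambda(x)\subset\pi N(x,1)\subset\pi N .
\]
As $\pi$ is arbitrary, $N(x,1)=N$. Finally, $\rho_g(N)=\rho_g(N(p,1))=N(x,1)=N$.
\end{proof}

\subsection{The local group}\label{localgroup}
Let $O=Np\subset\overline{B(p,1)}$ and $D_t=B(O,t)$. For $t\le 29$, the set $D_t$ is preserved by $N$, and it is connected if $t>1$. For a map $g$ defined at $p$, put $|g|=d(gp,O)$.

For $60\le t\le90$, let $J_t$ be the set of isometries $g:D_t\to B(gO,t)$ with $|g|\le2$. It is compact by (AA). Each $g\in J_t$ restricts to an element of $\cI_{60}(p,gp)$, and $gp\in B(p,4)$. By Propositions \ref{normal} and \ref{UC},
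\begin{equation}\label{gN}
gN=Ng\ \text{ as sets of maps on }D_{20},\qquad\text{and hence}\qquad gO=N(gp).
\end{equation}
Since $N$ is transitive on both $O$ and $gO$, the number $|g|$ is the Hausdorff distance between them. It follows that $|gn|=|g|$ for $n\in N$, that $|g^{-1}|=|g|$, and that $|gg'|\le|g|+|g'|$.

The next lemma recovers lost domain, at the cost of a factor in $N$.

\begin{lemma}\label{recover}
There are $60\le a<b<90$ with $b-a\le1$ such that every $g\in J_a$ agrees on $D_{20}$ with a product $g'n$, where $g'\in J_b$ and $n\in N$.
\end{lemma}

\begin{proof}
The set $P_t=\{g\in J_t:gO=O\}$ is a compact group. Choose a closed normal subgroup $P'\subset P_{60}$ which has Lie quotient and moves all points by at most $\delta$. Restricted to $B(P'p,50)$, it is a $\delta$-group at $p$. So its elements agree on $D$ with elements of $N$.

The images of the groups $P_t$, $60\le t<90$, in $P_{60}/P'$ decrease as $t$ grows. By (T) there is a least one, attained at some $t=a$. Take any $b\in(a,90)$ with $b-a\le1$. Then $P_a\subset P_bP'$, as maps on $D_{60}$.

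Given $g\in J_a$, choose $h\in\cI_{100}(p,gp)$. It restricts to an element of $J_b$, and $hO=gO$ by \eqref{gN}. Thus $h^{-1}g\in P_a$. Write $h^{-1}g=kn$ with $k\in P_b$ and $n\in P'$, and take $g'=hk$.
\end{proof}

We can now complete the proof of Theorem \ref{A}. Put $\sigma=b-a$ and
\[
\widehat G=\{gn|_{D_{20}}:g\in J_b,\ n\in N\},\qquad G=\{f\in\widehat G:|f|<\sigma\},
\]
with the topology of uniform convergence. The space $\widehat G$ is compact and metrizable, and $G$ is open in it. By Proposition \ref{UC}, restriction to $B(p,1)$ is injective on $\widehat G$. It is therefore a homeomorphism onto its image.

Let $f=gn$ and $f'=g'n'$ belong to $G$. Since $|g|,|g'|<b-a$, both $gg'$ and $g^{-1}$ are defined on $D_a$ and restrict to elements of $J_a$. By \eqref{gN} and Lemma \ref{recover}, the maps $f\circ f'$ and $f^{-1}$ agree on $B(p,1)$ with elements of $\widehat G$. These elements are unique and depend continuously on $f$ and $f'$. This defines an inversion on $G$, and a product on the open set of pairs with $|f\circ f'|<\sigma$. By Proposition \ref{UC}, the product agrees with composition on $D_{19}$. Hence $G$ is a locally compact local group of isometries acting on $(X,p)$. It is effective, again by Proposition \ref{UC}.

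It remains to check transitivity. Note that
\begin{equation}\label{contains}
h|_{D_{20}}\in G\quad\text{whenever }h\in\cI_{91}(p,x)\text{ and }d(p,x)<\sigma .
\end{equation}
Let $V$ be a neighborhood of the unit in $G$, and suppose that $x_i\to p$ with $x_i\notin Vp$. Choose $h_i\in\cI_{100}(p,x_i)$. A subsequence converges to some $k\in K_{100}(p)$. Along it, the maps $h_ik^{-1}$ converge to the unit in $G$ and send $p$ to $x_i$. This contradiction proves Theorem \ref{A}. \qed

\begin{rem}\label{tori}
In general no such local group contains all isometry germs at $p$. Let $X$ be the $\ell^2$-product of the flat tori $\mathbb R^2/2^{-i}\mathbb Z^2$, which is a compact homogeneous length space, and let $p$ be the origin. Rotating the $i$-th factor by $\pi/4$ gives an isometry of $B(p,2^{-i-2})$. It does not extend to $B(p,2^{-i})$. Indeed, by unique continuation, an extension would send a shortest closed geodesic of that factor through $p$ to a segment which is not closed.
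\end{rem}

\section{Proof of Theorem \ref{B}}\label{pfB}

From now on $d$ denotes the original distance. A \emph{sub-Finsler structure} on a manifold is a bracket generating distribution with a continuously varying norm. Its distance is the infimum of the lengths of the Lipschitz curves tangent to the distribution. The following proposition is the local form of (B2). The argument is essentially Berestovskii's \cite{Be1}, and we include it because the group acts only locally.

\begin{prop}\label{subF}
Let $Y$ be a local factor space of a Lie group $L$, with an invariant distance $d$ inducing its topology. Suppose that each point has a neighborhood any two points of which are joined by a geodesic of $Y$. Then $d$ agrees, near each point, with the distance of an invariant sub-Finsler structure.
\end{prop}

\begin{proof}
Let $o$ be the base point, $\mathfrak l$ the Lie algebra of $L$ and $\mathfrak h$ the isotropy subalgebra. Fix a norm $|\cdot|$ on $\mathfrak l$ and put
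\[
F(Z)=\limsup_{t\to0^+}\ t^{-1}d(o,e^{tZ}o)\in[0,\infty],\qquad Z\in\mathfrak l .
\]
Suppose that $t_i\to0^+$ and $Z_i\to Z$. Apply the triangle inequality to the first $\lfloor t/t_i\rfloor$ powers of $e^{t_iZ_i}$. For $t>0$ with $t|Z|$ below a fixed constant, this gives
\begin{equation}\label{lsc}
t^{-1}d(o,e^{tZ}o)\le\liminf_i\ t_i^{-1}d(o,e^{t_iZ_i}o).
\end{equation}
The same bound then holds for $F(Z)$. Taking $Z_i=Z$, we see that $d(o,e^{tZ}o)\le tF(Z)$ for such $t$. Taking $e^{t_iZ_i}=e^{t_iZ'}e^{t_iZ''}$, we see that $F$ is subadditive. Moreover $F$ is absolutely homogeneous, vanishes exactly on $\mathfrak h$, and is invariant under the isotropy. Thus $\tilde\Delta=\{F<\infty\}$ is a subspace, and $F$ is a norm on $\tilde\Delta/\mathfrak h\subset T_oY$. Translating these data defines an invariant normed distribution on $Y$.

Let $\mathfrak m$ be a complement of $\mathfrak h$. There is $C$ such that $|Z|\le C\,d(o,e^Zo)$ for all small $Z\in\mathfrak m$, since otherwise \eqref{lsc} would give a unit vector in $\mathfrak m$ on which $F$ vanishes. By invariance, coordinate charts are locally Lipschitz with respect to $d$. So a unit speed geodesic $\gamma$ is locally Lipschitz in coordinates, and differentiable almost everywhere. At a time $t$ of differentiability, translate $\gamma(t)$ to $o$ and write $\gamma(t+s)=e^{sZ_s}o$ with $Z_s\in\mathfrak m$. Then $Z_s$ converges to a vector $Z$ representing $\dot\gamma(t)$, and $F(Z)\le1$ by \eqref{lsc}. Hence $\gamma$ is tangent to the distribution, and its $F$-length is at most its $d$-length.

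Conversely, let $\gamma:[0,1]\to Y$ be a Lipschitz curve starting at $o$, tangent to the distribution and staying near $o$. Using a local section, lift it to a Lipschitz curve $g(t)$ in $L$ starting at the unit. Then $Z(t)=g(t)^{-1}\dot g(t)$ is bounded and lies in $\tilde\Delta$ almost everywhere. Replace $Z$ by its averages $Z_k$ on the intervals of finer and finer uniform partitions, and let $g_k$ be the corresponding curves in $L$. Then $g_k\to g$ uniformly and, by convexity,
\[
d(o,g_k(1)o)\le\int_0^1F(Z_k)\,dt\le\int_0^1F(Z)\,dt .
\]
So $d(o,\gamma(1))$ is at most the $F$-length of $\gamma$. By subdividing and translating, the same inequality holds for every Lipschitz curve tangent to the distribution. Hence the two distances agree locally.

Finally, the lifts of short geodesics from $o$ stay in the local subgroup whose Lie algebra is generated by $\tilde\Delta$. Since these geodesics fill a neighborhood of $o$, the orbit of this local subgroup has full dimension. Its Lie algebra contains $\mathfrak h$, so it equals $\mathfrak l$. The distribution is therefore bracket generating.
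\end{proof}

We now prove Theorem \ref{B}. Apply Theorem \ref{GY} to the local group $G$ of Theorem \ref{A}. After discarding finitely many $N_j$, we can choose a symmetric open neighborhood $V\subset\fG$ of the unit such that $VN_1=V$ and $V^{12}$ lies in the part of $\fG$ identified with a subset of $G$. By transitivity, the orbit map $V\to X$ is open. Put $U=Vp$. This open set is invariant under all the groups $N_j$.

\smallskip
(i) Give $X_j=N_j\backslash U$ the distance $d_j$ between orbits, and let $p_j$ be the image of $p$. Let $\varepsilon_j$ be the supremum of the diameters of the $N_j$-orbits in $U$. Then $\varepsilon_j\to0$, the distances $d_j$ increase, and
\[
0\le d(x,y)-d_j(N_jx,N_jy)\le\varepsilon_j\qquad\text{for all }x,y\in U .
\]
A decreasing sequence of compact orbits meets in exactly one point, so $U=\varprojlim X_j$.

Since $N_j$ is normal, the Lie group $\fG/N_j$ acts locally on $X_j$ by isometries. The orbit map $V/N_j\to X_j$ is continuous, open and onto. Two elements $g,g'$ have the same image exactly when $g^{-1}g'$ fixes $p_j$, and the stabilizer of $p_j$ is a closed sub-local group. Thus $X_j$ is a local factor space.

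\smallskip
(ii) Two nearby points of $X_j$ have representatives in $U$ realizing their distance. In a locally compact length space these representatives are joined by a short geodesic, which lies in $U$. Its projection is a geodesic of $X_j$. So Proposition \ref{subF} applies.

\smallskip
(iii) Let $m_j=\dim X_j$. Choose $m_j$ one-parameter subgroups of $\fG/N_j$ whose velocities at $p_j$ form a basis of the tangent space, and lift them to one-parameter subgroups $\gamma_k$ of $\fG$. Put $c(t)=\gamma_1(t_1)\cdots\gamma_{m_j}(t_{m_j})$. On a small closed cube $I^{m_j}$ around $0$, the map $t\mapsto c(t)p_j$ is a homeomorphism onto a neighborhood of $p_j$. Also $c(t)$ maps $N_jp$ bijectively onto the fiber over $c(t)p_j$. By compactness,
\begin{equation}\label{product}
I^{m_j}\times N_jp\to U,\qquad(t,y)\mapsto c(t)y,
\end{equation}
is a homeomorphism onto a neighborhood of $p$.

Suppose that $X$ has finite dimension near $p$. Then the $m_j$ are bounded, and we fix $j$ with $m_j$ maximal. For $i>j$, divide \eqref{product} by $N_i$. This shows that $N_i\backslash N_jp$, a coset space of the compact Lie group $N_j/N_i$, has dimension $m_i-m_j\le0$. So it is finite, and $N_jp$ is totally disconnected. But \eqref{product} also shows that $N_jp$ is locally connected, so it is finite. Therefore $N_ip=\{p\}$ for large $i$. By normality $N_i$ fixes every point of $U=Vp$, and $U=X_i$.

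If $X$ is locally contractible, then so is $N_1p$, by \eqref{product}. By Theorem \ref{HK} it is a manifold. Hence $X$ has finite dimension near $p$, and the previous case applies. \qed

\section{Proof of Theorem \ref{C}}\label{pfC}

If $X$ is compact, cover it by finitely many balls given by Lemma \ref{baire}. Their centers have pointed isometric balls of some common radius, and hence so do all points of $X$. It is thus enough to prove the second assertion. Closed balls in a complete, locally compact length space are compact. After rescaling, \eqref{norm} therefore holds at every point, and $\cI_{100}(x,y)\neq\emptyset$ for all $x,y\in X$.

Fix $p$, and let $G$ and $\sigma$ be as in Subsection \ref{localgroup}. The stabilizer $K$ of $p$ in $G$ is a group, since its elements satisfy $|k|=0$. It acts on $B(p,10)$, and it contains $K_{100}(p)$ by \eqref{contains}. Choose $h_x\in\cI_{100}(p,x)$ for every $x\in X$ and put
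\[
\cG(x,y)=h_yKh_x^{-1}\subset\cI_{10}(x,y).
\]
These sets do not depend on the choices, and they form a groupoid. Let $r=\sigma/2$.

\begin{lemma}\label{cont}
If $f\in\cG(x,y)$ and $x'\in B(x,r)$, then $f$ agrees near $x'$ with an element of $\cG(x',fx')$.
\end{lemma}

\begin{proof}
Write $f=h_ykh_x^{-1}$ and $y'=fx'$. Near $p$ we have
\[
h_{y'}^{-1}fh_{x'}=(h_{y'}^{-1}h_y)\,k\,(h_x^{-1}h_{x'}).
\]
By \eqref{contains}, the two outer factors belong to $G$, and $|\cdot|<r$ for each of them. Hence the product belongs to $G$. It fixes $p$, so it belongs to $K$.
\end{proof}

Let $E$ be the space of the germs at $x$ of the elements of $\cG(x,y)$, for all $x,y\in X$, with the sheaf topology. By Lemma \ref{cont} and Proposition \ref{UC}, the part of $E$ with source in $B(x,r)$ is a disjoint union of sheets, one for each $f\in\bigcup_y\cG(x,y)$. So the source map $E\to X$ is a covering which is trivial over every ball of radius $r$. The target map sends the sheet of $f$ isometrically onto $B(fx,r)$.

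Call a \emph{lasso} a path, followed by a loop contained in a ball of radius $r$, followed by the reversed path. Lassos generate a normal subgroup of $\pi_1(X)$. Let $\widetilde X\to X$ be the associated regular covering, with the lifted length metric (see \cite[\S2.5]{Sp} and \cite{SW}). Then $\widetilde X$ is a locally compact length space. Its deck group acts freely and properly discontinuously by isometries, with quotient $X$.

It remains to show that $\widetilde X$ is homogeneous. Take $\tilde x,\tilde y\in\widetilde X$ lying over $x,y$, and take $f\in\cG(x,y)$. Given a path $c$ starting at $x$, lift it to $E$ starting at the germ of $f$, and let $f_*c$ be the image of the lift under the target map. The operation $c\mapsto f_*c$ preserves lengths and homotopies with fixed endpoints. Lassos lift to loops in $E$, and $f_*$ sends them to lassos.

Hence we obtain a well defined map $\tilde f:\widetilde X\to\widetilde X$ by sending the endpoint of the lift of $c$ at $\tilde x$ to the endpoint of the lift of $f_*c$ at $\tilde y$. The same construction applied to $f^{-1}$ gives its inverse. Both maps preserve the lengths of paths, so $\tilde f$ is an isometry. It sends $\tilde x$ to $\tilde y$, which completes the proof. \qed

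\end{document}
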